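# No Lavrentiev gap for autonomous scalar Borel Lagrangians: the Alberti–Serra Cassano theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:\mathbb R\times\mathbb R^N\to[0,\infty]$ be a Borel function. We prove that every scalar Sobolev function $u$ with Lipschitz boundary values and $\int f(u,\nabla u)<\infty$ can be approximated, in norm and in energy, by Lipschitz functions with the same boundary values. We assume no convexity, continuity, coercivity or growth condition. The only hypothesis is a weak local boundedness condition, which cannot be dropped. The proof adapts the pyramid construction of Cellina and Bertin–Treu to pyramids whose slopes depend measurably on the height.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be bounded and open, let $1\le p<\infty$, and let $f:\mathbb R\times\mathbb R^N\to[0,\infty]$ be Borel. Put
$$F(u)=\int_\Omega f(u,\nabla u)\,dx .$$
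We say that $u_n\to u$ *in norm and energy* if
$$u_n\to u\ \text{ in }W^{1,p}(\Omega),\qquad f(u_n,\nabla u_n)\to f(u,\nabla u)\ \text{ in }L^1(\Omega).$$
The problem is whether every $u$ of finite energy is such a limit of Lipschitz functions. For integrands depending on $x$ this is false, and the failure is the Lavrentiev gap. Whether autonomy alone excludes the gap in several variables is a long-standing question; see [BB, BMT1].

### Previous results

- **Dimension one.** Alberti and Serra Cassano [ASC] proved the approximation for every Borel $f$ such that, for each $L$, $f$ is bounded on $[-L,L]\times[-c,c]$ for some $c>0$. Keeping both endpoint values requires a further condition [Ma].
- **Convex integrands.** For $N\ge2$, Bousquet [Bo] proved it when $f$ is continuous and convex in the gradient, following [BMT1]. The paper [BBCLM] extends this to integrands depending on $x$, and to integrands comparable to convex ones.
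- **Relaxation.** Bertin [Be] and Bertin–Huguet [BH] study non-convex integrands through the convex envelope $f^{**}$, under additional hypotheses. Bertin and Treu [BT] allow discontinuous, extended-valued integrands $f(\nabla u)$ that are superlinear and whose convex envelope is attained. Their approximations converge weakly, and the energies converge to $\int f^{**}(\nabla u)$ rather than to $F(u)$.
- **Bounded approximation.** In September 2026, Bousquet, Mariconda and Treu [BMT2] settled a conjecture of Mariconda and Treu: for every continuous $f$, one can approximate in norm and energy by *bounded* functions. They allow general domains and bounded Sobolev boundary data. This is the usual first step towards Lipschitz approximation.

To our knowledge, for $N\ge2$ the problem was open even for general continuous $f$. We solve it for Borel $f$.

### New results

We write $B_r(x)$ for the closed ball, $B_r=B_r(0)$, and $\operatorname{co}$ for the convex hull. For $\Lambda\ge0$ consider the following condition.

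> **(H$_\Lambda$)** For every $L>0$ there is a finite set $P\subset\mathbb R^N$ such that $B_\Lambda\subset\operatorname{int}\operatorname{co}P$ and $f$ is bounded on $[-L,L]\times P$.

If $f$ is bounded on bounded sets, (H$_\Lambda$) holds for all $\Lambda$. Condition (H$_0$) is weaker than the hypothesis of [ASC].

**Theorem 1.1.**

(a) *Let $\Omega$ have Lipschitz boundary, let $\varphi:\mathbb R^N\to\mathbb R$ be $\Lambda$-Lipschitz, and assume* (H$_\Lambda$). *Every $u\in\varphi+W^{1,p}_0(\Omega)$ with $F(u)<\infty$ is the limit in norm and energy of Lipschitz functions equal to $\varphi$ outside $\Omega$. In particular, $F$ has the same infimum over Lipschitz and over Sobolev functions with boundary values $\varphi$.*

(b) *Assume* (H$_0$). *Let $V\supset\overline\Omega$ be bounded and open, and let $u\in W^{1,p}(V)$ satisfy $f(u,\nabla u)\in L^1(V)$. Then $u$ is the limit in norm and energy on $\Omega$ of Lipschitz functions.*

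**Theorem 1.2.** *In Theorem 1.1(a), suppose that $f$ is bounded on bounded sets. Then the approximations can be chosen with $u_n\in\varphi+C^1_c(\Omega)$ and $|\{u_n\ne u\}|\to0$. If $f$ is also continuous, then $u$ is a limit in norm and energy of functions in $\varphi+C_c^\infty(\Omega)$.*

Section 6 shows that (H$_\Lambda$) cannot be dropped and that $C^1$ cannot be replaced by $C^2$. It also shows that, without convexity, the usual conditions on the $x$-dependence are no substitute for autonomy. For vector-valued $u$, autonomous gaps do occur [AM].

### Method

The key idea of [BT], which refines a construction of Cellina [Ce], is to replace a function near a point of differentiability by its minimum with a small pyramid whose slopes are cheap for $f$. Vitali's theorem then exhausts the domain. No cut-off function appears, so $f$ is evaluated only at the chosen slopes.

We observe that this works for any function within $o(r)$ of a pyramid of size $r$. The faces can therefore be curved, so as to follow slopes that depend only measurably on the height (Section 3).

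We apply this to a local quantile of $u$ (Section 4). The quantile is a level set of the mollified subgraph, a device due to Bousquet [Bo]. We flatten it at the heights where $u$ is steep, in the spirit of the reparametrisation in [ASC]. Finally, a median of two quantiles restores the boundary values (Section 5).

### Standard tools

Lipschitz functions are defined on all of $\mathbb R^N$ unless stated otherwise. Besides Lusin's theorem and disintegration of measures, we use three facts.

**(T1)** If $v\in W^{1,1}_{\rm loc}$ and $Z\subset\mathbb R$ is null, then $\nabla v=0$ a.e. on $v^{-1}(Z)$. In particular, two Sobolev functions have equal gradients a.e. where they coincide. Also $\nabla(\psi\circ v)=\psi'(v)\nabla v$ for Lipschitz $\psi$, the product being read as $0$ where $\nabla v=0$ [SV].

**(T2)** Let $\mathcal E$ be a family of compact sets and let $A\subset\mathbb R^N$. Suppose that for each $x\in A$ there are $\kappa(x)>0$ and arbitrarily small $r$ such that $B_{\kappa(x) r}(x)\subset E\subset B_r(x)$ for some $E\in\mathcal E$. Then countably many disjoint members of $\mathcal E$ cover almost all of $A$ [Sa, Ch. IV, Thm. 3.1].

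**(T3)** If $G\subset\mathbb R\times\mathbb R^N$ is Borel, its projection to $\mathbb R$ is Lebesgue measurable. On that projection there is a Lebesgue measurable map $\zeta$ with $(t,\zeta(t))\in G$ [Ke, 18.1 and 21.10].

We first work under a stronger condition, which is removed in Section 5.

> **(B$_\Lambda$)** For every $L>0$ there is $c>\Lambda$ such that $f$ is bounded on $[-L,L]\times B_c$.

## 2. Pyramids

Let $w$ be Lipschitz and differentiable at $x$. Let $P$ be a finite set with $\nabla w(x)\in\operatorname{int}\operatorname{co}P$. There are $0<\alpha\le\beta$ such that
$$\alpha|y|\le\max_{\xi\in P}\,(\xi-\nabla w(x))\cdot y\le\beta|y|\qquad\text{for all }y.$$
The *straight pyramids* at $x$ with slopes $P$ are
$$\Pi_r(y)=w(x)+\max_{\xi\in P}\xi\cdot(y-x)-\frac{\alpha r}2 .$$
A *family of pyramids* at $x$ consists of Lipschitz functions $\pi_r:B_r(x)\to\mathbb R$, defined for all small $r$, such that $\sup_{B_r(x)}|\pi_r-\Pi_r|=o(r)$ for some $P$ as above.

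For small $r$, differentiability gives $\pi_r>w$ on $\partial B_r(x)$ and $\pi_r<w$ on $B_{\alpha r/(4\beta)}(x)$. Hence the *base*
$$E_r=\{y\in B_r(x):\pi_r(y)\le w(y)\}$$
is compact and contains $B_{\alpha r/(4\beta)}(x)$. The function $(w-\pi_r)1_{E_r}$ is Lipschitz, compactly supported and of size $O(r)$. In particular,
$$\int_{E_r}\nabla\pi_r=\int_{E_r}\nabla w.\tag{2.1}$$

Suppose in addition that $0\notin P$ and that $w(x)$ is a density point of a closed set $T\subset\mathbb R$. Fubini's theorem, applied to each affine piece, gives
$$|B_r(x)\cap\{\Pi_r\notin T\}|=o(r^N).\tag{2.2}$$

**Lemma 2.1 (covering).** *Let $w$ be Lipschitz, $U$ bounded and open, $A\subset U$, and $\eta,R>0$. At almost every $x\in A$, let a family of $R$-Lipschitz pyramids be given, for $0<r<r(x)$. Then countably many of these pyramids $\pi^k$ have disjoint bases $E^k\subset U$ covering almost all of $A$, and the function*
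$$z=\pi^k\ \text{ on }E^k,\qquad z=w\ \text{ elsewhere}$$
*is $\max(R,\operatorname{Lip}w)$-Lipschitz and satisfies $w-\eta\le z\le w$.*

*Proof.* Keep only radii so small that the properties above hold, $B_r(x)\subset U$, and $|w-\pi_r|\le\eta$. Apply (T2). The functions $w-\sum_{k\le n}(w-\pi^k)1_{E^k}$ are Lipschitz. By (T1), their gradients are bounded by $\max(R,\operatorname{Lip}w)$. They converge pointwise to $z$. ∎

The next lemma solves a differential inclusion. Without the set $T$ it is a standard kind of convex integration result; compare [BF, MS]. We need the control of $T$ because $f$ is only measurable in its first variable.

**Lemma 2.2.** *Let $\zeta_0,\dots,\zeta_N:\mathbb R\to B_R$ be continuous, and put $S(t)=\operatorname{int}\operatorname{co}\{\zeta_i(t)\}_i$. Let $T\subset\mathbb R$ be closed and let $U$ be bounded and open. Let $v_0$ be Lipschitz, with $0\ne\nabla v_0\in S(v_0)$ a.e. in $U$. For every $\eta>0$ there is a Lipschitz function $v$, equal to $v_0$ outside $U$, such that $|v-v_0|\le\eta$ and*
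$$\nabla v\in\{\zeta_0(v),\dots,\zeta_N(v)\}\ \text{ a.e. in }U,\qquad |U\cap\{v\notin T\}|\le|U\cap\{v_0\notin T\}|+\eta .$$

*Proof.* Put $R'=\max(R,\operatorname{Lip}v_0)$. We construct $R'$-Lipschitz functions $v_k$, $k\geq1$, equal to $v_0$ outside $U$, such that
$$0\ne\nabla v_k\in S(v_k),\qquad \min_i|\nabla v_k-\zeta_i(v_k)|<1/k\qquad\text{a.e. in }U,\tag{2.3}$$
$$|U\cap\{v_k\notin T\}|\le|U\cap\{v_{k-1}\notin T\}|+2^{-k}\eta .\tag{2.4}$$

Suppose $v_{k-1}$ is given. For a.e. $x\in U$, it is differentiable at $x$, and $t=v_{k-1}(x)$, $\xi=\nabla v_{k-1}(x)$ satisfy $0\neq\xi\in S(t)$. By (T1), we may also assume that either $t\notin T$ or $t$ is a density point of $T$.

Use straight pyramids at $x$ with slopes $\xi_i=\xi+\lambda(\zeta_i(t)-\xi)$. Choose $\lambda<1$ close to $1$, so that $\xi_i\ne0$ and $|\xi_i-\zeta_i(t)|<1/k$ for all $i$. These slopes lie in $S(t)$. By continuity of the $\zeta_i$, the function $\Pi_r$ satisfies (2.3) on $B_r(x)$ for small $r$. For small $r$ we also have
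$$|E_r\cap\{\Pi_r\notin T\}|\le|E_r\cap\{v_{k-1}\notin T\}|+2^{-k}\eta\,|E_r|/|U| .$$
Indeed, if $t\notin T$, the first term on the right equals $|E_r|$. Otherwise (2.2) applies. Lemma 2.1 now gives $v_k$, with $\|v_k-v_{k-1}\|_\infty\le\eta_k$ for any prescribed $\eta_k>0$.

Take $\eta_1\le\eta/2$ and $\eta_{k+1}\le\eta_k/2$. Once $v_k$ is known, also take $\eta_{k+1}$ so small that
$$\Big|\int_U\nabla v_k\cdot(\nabla v-\nabla v_k)\Big|\le\frac1k$$
for every $R'$-Lipschitz $v$ with $\|v-v_k\|_\infty\le2\eta_{k+1}$. This is possible because uniform convergence of $R'$-Lipschitz functions implies weak convergence of their gradients in $L^2(U)$.

The $v_k$ converge uniformly to some $v$, which satisfies all these inequalities. Hence $\nabla v_k\rightharpoonup\nabla v$ and $\|\nabla v_k\|_{L^2(U)}\to\|\nabla v\|_{L^2(U)}$, so the gradients converge strongly. The inclusion follows from (2.3). Since $T$ is closed, $1_{\{v\notin T\}}\le\liminf_k1_{\{v_k\notin T\}}$. The measure bound follows from (2.4) and Fatou's lemma. ∎

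## 3. Curved pyramids for Borel integrands

Assume (B$_0$). To obtain strong convergence we relax a penalised integrand instead of $f$:
$$h(x,t,\xi)=|t-\theta_0(x)|^p+|\xi-\theta_1(x)|^p+|f(t,\xi)-\theta_2(x)| .\tag{3.1}$$
Here $\theta_0,\theta_2\in C_c(\mathbb R^N)$ and $\theta_1\in C_c(\mathbb R^N;\mathbb R^N)$. For $R>0$ put
$$D_R(t)=\{\zeta:\ |\zeta|<R,\ f(t,\zeta)<\infty\}.$$

An *$R$-splitting* of $(t,\xi)$ is a probability measure $\nu$ with barycentre $\xi$ that is concentrated on $D_R(t)$ and gives positive mass to $\operatorname{int}D_R(t)$. Its *cost at $x$* is $\int h(x,t,\zeta)\,d\nu(\zeta)$.

**Proposition 3.1.** *There is a Borel null set $\mathcal N\subset\mathbb R\times\mathbb R^N$, depending only on $f$, with the following property. Let $w$ be Lipschitz, $e\in L^1(\Omega)$ and $R>0$. Suppose that for a.e. $x\in\Omega$ one of the following holds:*

1. *$h(x,w(x),\nabla w(x))\le e(x)$;*
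2. *$(w(x),\nabla w(x))$ lies outside $\mathcal N$ and has an $R$-splitting whose cost at $x$ is at most $e(x)$.*

*Then for every $\eta>0$ there is a Lipschitz function $z\le w$ with*
$$\int_\Omega h(x,z,\nabla z)\,dx\le\int_\Omega(e+\eta)\,dx .$$

*Proof.* **Step 1: the set $\mathcal N$.** Let $(O_j)$ be a countable base of $\mathbb R^N\times\mathbb R$. Apply (T3) to each set $\{(t,\xi):(\xi,f(t,\xi))\in O_j\}$, and extend the selection by $0$. Recall that $f(t,0)<\infty$. We obtain measurable maps $\zeta_j:\mathbb R\to\mathbb R^N$ such that, for every $t$,
$$\big\{(\zeta_j(t),f(t,\zeta_j(t)))\big\}_j\ \text{ is a dense subset of }\ \{(\xi,f(t,\xi)):f(t,\xi)<\infty\}.\tag{3.2}$$
By Lusin's theorem, there are compact sets $T_k$, covering almost all of $\mathbb R$, such that the restrictions of all $\zeta_j$ and all $f(\cdot,\zeta_j(\cdot))$ to each $T_k$ are continuous.

Let $\mathcal N$ consist of the pairs $(t,\xi)$ such that either

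- $t$ is not a density point of any $T_k$; or
- $t\in\bigcup_kT_k$ and $\xi$ is a convex combination of at most $N$ of the vectors $\zeta_j(t)$.

The first set is Borel and null. The second is a countable union of compact sets with null $t$-sections. So $\mathcal N$ is Borel and null.

Now fix a point $x$ where alternative 2 holds, where $w$ is differentiable, and which is a Lebesgue point of $\nabla w$ and $e$. Write $t_0=w(x)$ and $\xi_0=\nabla w(x)$, and let $\nu$ be the splitting.

**Step 2: a cheap simplex.** We have $\xi_0\in\operatorname{int}\operatorname{co}D_R(t_0)$. Otherwise some $n\ne0$ satisfies $n\cdot(\zeta-\xi_0)\ge0$ on $D_R(t_0)$, with strict inequality in the interior, and integration against $\nu$ gives a contradiction.

Let $J=\{j:|\zeta_j(t_0)|<R\}$. By (3.2), the convex hulls of $\{\zeta_j(t_0)\}_{j\in J}$ and of $D_R(t_0)$ have the same closure, and hence the same interior. Define
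$$G(\xi)=\inf\Big\{\sum_{j\in J}\lambda_jh(x,t_0,\zeta_j(t_0)):\ \sum_{j\in J}\lambda_j\zeta_j(t_0)=\xi\Big\},$$
where the infimum is over finite convex combinations. The function $G$ is convex, nonnegative and finite near $\xi_0$. So it has a supporting affine function $\ell_0$ at $\xi_0$. By (3.1) and (3.2), $\ell_0\le h(x,t_0,\cdot)$ on $D_R(t_0)$. Therefore
$$G(\xi_0)=\int\ell_0\,d\nu\le e(x).$$

Choose a finite convex combination with barycentre $\xi_0$ and cost less than $e(x)+\eta$. The weights on these finitely many points that have barycentre $\xi_0$ form a polytope. The cost is minimised at a vertex of this polytope, and the support of a vertex is affinely independent. Since $(t_0,\xi_0)\notin\mathcal N$, that support has exactly $N+1$ points.

Relabel the corresponding maps as $\zeta_0,\dots,\zeta_N$. Then $\xi_0$ lies in the open simplex $S=\operatorname{int}\operatorname{co}\{\zeta_i(t_0)\}_{i=0}^N$. The affine function $\ell$ defined by $\ell(\zeta_i(t_0))=h(x,t_0,\zeta_i(t_0))$ satisfies
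$$\ell(\xi_0)<e(x)+\eta .\tag{3.3}$$

**Step 3: curved pyramids.** Choose $k$ such that $t_0$ is a density point of $T_k$. Let $T$ be the intersection of $T_k$ with a closed interval centred at $t_0$, so short that $|\zeta_i|\le R$ on $T$ for $0\le i\le N$. Extend $\zeta_i|_T$ to a continuous map $\hat\zeta_i:\mathbb R\to B_R$.

Choose $c\in(0,R]$ such that $f$ is bounded on $[t_0-1,t_0+1]\times B_c$. Put
$$\tau(t)=t_0+\int_{t_0}^t\Big(1_T+\frac Rc\,1_{\mathbb R\setminus T}\Big),\qquad \psi=\tau^{-1},\qquad T'=\tau(T).$$
Then $\psi'=1$ a.e. on the compact set $T'$, and $\psi'=c/R$ outside $T'$. Since $\tau$ is bi-Lipschitz and fixes $t_0$, this point is a density point of $T'$. Hence $\psi(t)=t+o(|t-t_0|)$.

Take a finite set $P\subset S\setminus\{0\}$ with $\xi_0\in\operatorname{int}\operatorname{co}P$, and let $\Pi_r$ be the corresponding straight pyramids at $x$. For small $r$, Lemma 2.2 applies to the maps $\hat\zeta_i\circ\psi$, the set $T'$, the domain $\operatorname{int}B_r(x)$ and the function $\Pi_r$, with tolerance $r^{N+1}$. Call the result $v_r$, and set
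$$\pi_r=\psi\circ v_r .$$
Then $\sup_{B_r(x)}|\pi_r-\Pi_r|=o(r)$, so $(\pi_r)$ is a family of $R$-Lipschitz pyramids at $x$. We estimate its energy on two parts of $B_r(x)$.

- Almost everywhere on $\{v_r\in T'\}$ we have $\pi_r\in T$ and $\nabla\pi_r\in\{\zeta_i(\pi_r)\}_i$. By continuity on $T$, we get $h(\cdot,\pi_r,\nabla\pi_r)=\ell(\nabla\pi_r)+o(1)$ there, uniformly as $r\to0$.
- The set $\{v_r\notin T'\}$ has measure $o(r^N)$, by (2.2) and Lemma 2.2. On it $|\nabla\pi_r|\le c$ a.e. So $h(\cdot,\pi_r,\nabla\pi_r)$ and $\ell(\nabla\pi_r)$ are bounded there, independently of $r$.

Using (2.1) and the Lebesgue point property, we obtain
$$\int_{E_r}h(\cdot,\pi_r,\nabla\pi_r)=\int_{E_r}\ell(\nabla\pi_r)+o(r^N)=\int_{E_r}\ell(\nabla w)+o(r^N)=|E_r|\big(\ell(\xi_0)+o(1)\big).$$
By (3.3), this is at most $\int_{E_r}(e+\eta)$ for all small $r$.

**Step 4: covering.** Apply Lemma 2.1 with these pyramids, with $U=\Omega$, and with $A$ the set where alternative 1 fails. Step 3 bounds the energy of $z$ on each base. Almost everywhere outside the bases, $(z,\nabla z)=(w,\nabla w)$ and alternative 1 holds. Summing gives the claim. ∎

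## 4. Interior approximation by quantiles

Fix a smooth probability density $\rho_1$, supported in $B_1$ and positive on $B_{1/2}$. Put $\rho_\varepsilon=\varepsilon^{-N}\rho_1(\cdot/\varepsilon)$. For a given $u$, write
$$\operatorname{Err}(z)=|z-u|^p+|\nabla z-\nabla u|^p+|f(z,\nabla z)-f(u,\nabla u)| .$$

**Proposition 4.1.** *Assume* (B$_0$). *Let $u$ and $V$ be as in Theorem 1.1(b), and let $0<\gamma<1/2$. For small $\varepsilon>0$ there are Lipschitz functions $z_\varepsilon$ such that $\int_\Omega\operatorname{Err}(z_\varepsilon)\to0$ as $\varepsilon\to0$ and, for all $x\in\Omega$ and $t\in\mathbb R$,*
$$(\rho_\varepsilon*1_{\{u\le t\}})(x)\ge\gamma\quad\Longrightarrow\quad z_\varepsilon(x)\le t .\tag{4.1}$$

*Proof.* Take Borel representatives of $u$ and $\nabla u$, and set $u=0$ outside $V$. Fix $h$ as in (3.1). Fix $\varepsilon<\operatorname{dist}(\Omega,\partial V)$ and write $\rho=\rho_\varepsilon$.

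**Step 1: disintegration.** Let $Z\subset\mathbb R$ be a Borel null set carrying the singular part of the image of Lebesgue measure on $V$ under $u$. Disintegration gives a Borel family of finite measures $\sigma_t$ on $V$ such that
$$\int_{V\setminus u^{-1}(Z)}g\,dy=\int_{\mathbb R}\int g\,d\sigma_t\,dt\qquad\text{for all Borel }g\ge0.$$
Enlarge $Z$ by a null set so that, for $t\notin Z$, the measure $\sigma_t$ is concentrated on $\{u=t\}$ and $|\nabla u|^p+f(u,\nabla u)$ is $\sigma_t$-integrable. Put $\sigma_t=0$ for $t\in Z$. By (T1), $\nabla u=0$ a.e. on $V\cap u^{-1}(Z)$.

**Step 2: parameters.** Choose $L$ such that $\rho*1_{\{|u|\ge L\}}\le\gamma/4$ on $\Omega$. By (B$_0$), there are $c,M>0$ such that $h\le M$ on $\mathbb R^N\times[-L,L]\times B_c$. For $R>c$ and $\delta>0$ put
$$\beta_R(t)=\|\rho\|_\infty\int_{\{|\nabla u|\ge R\}}|\nabla u|\,d\sigma_t,\qquad m(t)=\delta+\frac{\beta_R(t)}c .$$
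Since $\nabla u\in L^1(V)$, we have $\int\beta_R\,dt\to0$ as $R\to\infty$. Fix $R$ large and $\delta$ small, so that
$$\int_{-L}^Lm\,dt+c\delta\sup_{x\in\Omega}|x|<\frac\gamma4,\qquad 2M|\Omega|\int_{-L}^Lm\,dt\le\varepsilon .\tag{4.2}$$
For $a\in\mathbb R^N$ define
$$q(x,t)=\int\rho(x-y)\,d\sigma_t(y)+m(t),\qquad b(x,t)=\int\rho(x-y)\nabla u(y)\,d\sigma_t(y)+a .$$
For fixed $(x,t)$, the map $a\mapsto b/q$ is an affine bijection. Almost every $t$-section of $\mathcal N$ is null. By Fubini's theorem we can therefore fix $a$, with $|a|<c\delta$, such that
$$\Big(t,\frac{b(x,t)}{q(x,t)}\Big)\notin\mathcal N\qquad\text{for a.e. }(x,t)\in\Omega\times\mathbb R .\tag{4.3}$$

**Step 3: quantiles.** Define
$$\Phi(x,t)=(\rho*1_{\{u\le t\}})(x)+\int_0^tm-a\cdot x,\qquad w_s(x)=\min\{t:\Phi(x,t)\ge s\}.$$
The function $\Phi$ is Lipschitz in $x$, uniformly in $t$. It is right-continuous in $t$, and $\Phi(x,t)-\delta t$ is nondecreasing in $t$. Hence $w_s(x)$ is well defined and Lipschitz in $(x,s)$, and
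$$w_s(x)\le t\iff s\le\Phi(x,t).\tag{4.4}$$

Let $I=[\gamma/2,3\gamma/4]$. By (4.2), $\Phi(x,t)$ differs from $(\rho*1_{\{u\le t\}})(x)$ by less than $\gamma/4$ on $\Omega\times[-L,L]$. By the choice of $L$ and (4.4), for $s\in I$ we have $|w_s|\le L$ on $\Omega$, and $w_s$ satisfies (4.1).

By (4.4), the image of $ds$ under $s\mapsto w_s(x)$ is the Stieltjes measure of $\Phi(x,\cdot)$. Thus, for $x\in\Omega$ and Borel $g\ge0$,
$$\int_{\mathbb R} g(w_s(x))\,ds=\int_{\mathbb R\setminus Z}g(t)\,q(x,t)\,dt+\int_{u^{-1}(Z)}\rho(x-y)\,g(u(y))\,dy .\tag{4.5}$$

**Step 4: the gradient of a quantile.** We claim that for a.e. $(x,s)\in\Omega\times\mathbb R$, with $t=w_s(x)$,
$$\nabla w_s(x)=\frac{b(x,t)}{q(x,t)}\ \text{ if }t\notin Z,\qquad \nabla w_s(x)=0\ \text{ if }t\in Z.\tag{4.6}$$
The second case is (T1).

For the first, fix $x\in\Omega$ such that $w_s$ is differentiable at $x$ for a.e. $s$. Almost every $x$ has this property. Let $g\in C_c(\mathbb R)$ and $G(t)=\int_{-\infty}^tg$. By (4.4) and Fubini's theorem,
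$$\begin{aligned}\int\big[G(w_s(x'))-G(w_s(x))\big]\,ds&=\int g(t)\big[\Phi(x,t)-\Phi(x',t)\big]\,dt\\&=(\rho*G(u))(x')-(\rho*G(u))(x)+a\cdot(x'-x)\int g .\end{aligned}$$
For $x'$ near $x$, the integrand on the left is $O(|x'-x|)$ and vanishes for $s$ outside a fixed bounded set. Differentiating at $x'=x$ gives
$$\int g(w_s(x))\nabla w_s(x)\,ds=\int g(t)\,b(x,t)\,dt .$$
This is an equality of Radon measures in $t$. It therefore holds for every bounded Borel $g$ with compact support.

Take $g(t)=1_{\mathbb R\setminus Z}(t)\,k(\Phi(x,t))$ with $k\in C_c(\mathbb R)$. The function $\Phi(x,\cdot)$ is continuous at every point outside $Z$. So $\Phi(x,w_s(x))=s$ whenever $w_s(x)\notin Z$. Rewriting the right side by (4.5), we find
$$\int_{\{s:\,w_s(x)\notin Z\}}k(s)\Big[\nabla w_s(x)-\frac bq(x,w_s(x))\Big]ds=0 .$$
Since $k$ is arbitrary, (4.6) follows.

**Step 5: a splitting.** Let $x\in\Omega$ and $t\in[-L,L]\setminus Z$. Put
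$$m^*=m(t)+\int_{\{|\nabla u|\ge R\}}\rho(x-y)\,d\sigma_t(y),\qquad \xi^*=\frac1{m^*}\Big(a+\int_{\{|\nabla u|\ge R\}}\rho(x-y)\nabla u(y)\,d\sigma_t(y)\Big).$$
Then $m\le m^*\le m+\beta_R/R\le2m$, and $|\xi^*|\le(|a|+\beta_R)/m<c$. In particular, $\xi^*\in\operatorname{int}D_R(t)$. Define a measure $\nu$ by
$$\int g\,d\nu=\frac1{q(x,t)}\Big(\int_{\{|\nabla u|<R\}}\rho(x-y)\,g(\nabla u(y))\,d\sigma_t(y)+m^*g(\xi^*)\Big).$$
This is an $R$-splitting of $(t,b(x,t)/q(x,t))$. Its cost at $x$ is at most
$$e(x,t):=\frac1{q(x,t)}\Big(\int\rho(x-y)\,h(x,t,\nabla u(y))\,d\sigma_t(y)+2M\,m(t)\Big).$$
For $t\in Z$, put $e(x,t)=h(x,t,0)$.

By (4.5), a null set of heights $t\notin Z$ corresponds to a null set of parameters $s$. So (4.3) and (4.6) show that, for a.e. $s\in I$, the function $w_s$ satisfies the alternatives of Proposition 3.1 a.e. in $\Omega$, with cost $e(x,w_s(x))$. Moreover, (4.5) and (4.2) give
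$$\int_I\int_\Omega e(x,w_s(x))\,dx\,ds\le J_\varepsilon+\varepsilon,$$
where
$$J_\varepsilon=\int_\Omega\int\rho_\varepsilon(x-y)\,h(x,u(y),\nabla u(y))\,dy\,dx<\infty .$$
Choose such an $s$ for which the inner integral is at most its mean over $I$. Proposition 3.1 gives a Lipschitz function $z\le w_s$ with
$$\int_\Omega h(x,z,\nabla z)\,dx\le\frac4\gamma(J_\varepsilon+\varepsilon)+\varepsilon .\tag{4.7}$$
Since $z\le w_s$, the function $z$ satisfies (4.1).

**Step 6: conclusion.** Let $i(\varepsilon)$ be the infimum of $\int_\Omega\operatorname{Err}(z)$ over all Lipschitz $z$ satisfying (4.1). This number does not depend on $h$.

Put $\vartheta=\int_Vh(y,u,\nabla u)\,dy$. Uniform continuity of the $\theta_i$ gives $\limsup_{\varepsilon\to0}J_\varepsilon\le2^{p-1}\vartheta$. Also,
$$\operatorname{Err}(z)\le2^{p-1}\big(h(\cdot,z,\nabla z)+h(\cdot,u,\nabla u)\big).$$
Hence (4.7) gives $\limsup_{\varepsilon\to0}i(\varepsilon)\le C(p,\gamma)\,\vartheta$.

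We can make $\vartheta$ arbitrarily small by choosing $\theta_0,\theta_1$ close to $u,\nabla u$ in $L^p(V)$ and $\theta_2$ close to $f(u,\nabla u)$ in $L^1(V)$. So $i(\varepsilon)\to0$. ∎

## 5. Boundary values and proofs of the theorems

Write $\operatorname{med}$ for the median of three numbers, and put $d(x)=\operatorname{dist}(x,\mathbb R^N\setminus\Omega)$.

**Proposition 5.1.** *Assume* (B$_\Lambda$). *Let $\Omega$ be any bounded open set and let $\varphi$ be $\Lambda$-Lipschitz. Let $u\in W^{1,p}_{\rm loc}(\mathbb R^N)$ equal $\varphi$ a.e. outside $\Omega$, with $F(u)<\infty$. Suppose there are $\kappa,r_0>0$ such that*
$$|B_r(y)\cap\{u=\varphi\}|\ge\kappa r^N\qquad\text{for all }y\notin\Omega,\ 0<r\le r_0 .\tag{5.1}$$
*Then $u$ is the limit in norm and energy of Lipschitz functions equal to $\varphi$ outside $\Omega$.*

*Proof.* Let $V\supset\overline\Omega$ be an open ball, and put $L=\sup_V|\varphi|+(\Lambda+1)\operatorname{diam}\Omega$. Choose $c\in(\Lambda,\Lambda+1]$ such that $f$ is bounded on $[-L,L]\times B_c$. Then $f(u,\nabla u)\in L^1(V)$. Define
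$$U^+(x)=\min_{y\notin\Omega}\big(\varphi(y)+c|x-y|\big),\qquad U^-(x)=\max_{y\notin\Omega}\big(\varphi(y)-c|x-y|\big).$$
These functions are $c$-Lipschitz and bounded by $L$ on $\Omega$. They satisfy $U^-\le\varphi\le U^+$, with equality outside $\Omega$. In particular, $\operatorname{Err}(U^\pm)$ and $\operatorname{Err}(\varphi)$ are integrable on $\Omega$.

Put $C_0=(c+\Lambda)/(c-\Lambda)$ and $r=\varepsilon/(2C_0+2)$, with $\varepsilon$ small. Let $d(x)=r$, and let $y$ attain the minimum defining $U^+(x)$. Then
$$\varphi(x)+(c-\Lambda)|x-y|\le U^+(x)\le\varphi(x)+(c+\Lambda)r .$$
So $r\le|x-y|\le C_0r$, and $B_r(y)\subset B_{\varepsilon/2}(x)$. On $B_r(y)\cap\{u=\varphi\}$ we have $u\le\varphi(y)+\Lambda r\le U^+(x)$.

By (5.1), there is $\gamma\in(0,1/2)$, independent of $\varepsilon$ and $x$, such that
$$(\rho_\varepsilon*1_{\{u\le U^+(x)\}})(x)\ge\gamma .$$
Symmetrically, $(\rho_\varepsilon*1_{\{u\ge U^-(x)\}})(x)\ge\gamma$.

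Apply Proposition 4.1 to $u$, and also to $-u$ with the integrand $f(-t,-\xi)$. We obtain Lipschitz functions $z_\varepsilon$ and $z_\varepsilon'$, both converging to $u$ in norm and energy, such that
$$z_\varepsilon\le U^+\quad\text{and}\quad z'_\varepsilon\ge U^-\qquad\text{on }\{d=r\}.$$
Let $v_\varepsilon=\operatorname{med}(z_\varepsilon,\varphi,z'_\varepsilon)$. On $\{d=r\}$, two of the three entries are at most $U^+$ and two are at least $U^-$. So $U^-\le v_\varepsilon\le U^+$ there. Consequently
$$u_\varepsilon=\begin{cases}v_\varepsilon&\text{on }\{d\ge r\},\\ \operatorname{med}(U^-,v_\varepsilon,U^+)&\text{on }\{d\le r\}\end{cases}$$
is Lipschitz and equals $\varphi$ outside $\Omega$. By (T1), a.e. in $\Omega$,
$$\operatorname{Err}(u_\varepsilon)\le\operatorname{Err}(z_\varepsilon)+\operatorname{Err}(z'_\varepsilon)+1_{\{v_\varepsilon=\varphi\ne u\}}\operatorname{Err}(\varphi)+1_{\{d\le r\}}\big(\operatorname{Err}(U^+)+\operatorname{Err}(U^-)\big).$$
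Since $v_\varepsilon$ lies between $z_\varepsilon$ and $z'_\varepsilon$, it converges to $u$ in measure on $\Omega$. Hence $|\Omega\cap\{v_\varepsilon=\varphi\ne u\}|\to0$. Also $|\Omega\cap\{d\le r\}|\to0$. Therefore $\int_\Omega\operatorname{Err}(u_\varepsilon)\to0$. ∎

### Proof of Theorem 1.1

Under (B$_0$), part (b) follows from Proposition 4.1. Under (B$_\Lambda$), part (a) follows from Proposition 5.1: extend $u$ by $\varphi$, and note that (5.1) holds by the exterior cone property of Lipschitz domains.

Now assume only (H$_\Lambda$), with $\Lambda=0$ in case (b). For each integer $j\ge1$, make three choices:

- let $P_j$ be the set given by (H$_\Lambda$) for $L=j+1$;
- choose $c_j>\Lambda$ with $B_{c_j}\subset\operatorname{int}\operatorname{co}P_j$;
- let $M_j$ bound $1+|\xi|^p+f(t,\xi)$ on $[-j-1,j+1]\times P_j$.

With $j(t)=\lfloor|t|\rfloor+1$, put
$$f_k(t,\xi)=\begin{cases}\min\{f(t,\xi),\,kM_{j(t)}\}&\text{if }|\xi|\le c_{j(t)},\\ f(t,\xi)&\text{otherwise.}\end{cases}$$
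Each $f_k$ satisfies (B$_\Lambda$), and $f_k\uparrow f$. By the case already proved, there are Lipschitz functions $w_k$, equal to $\varphi$ outside $\Omega$ in case (a), such that
$$w_k\to u\ \text{ in }W^{1,p}(\Omega),\qquad g_k:=f_k(w_k,\nabla w_k)\to f(u,\nabla u)\ \text{ in }L^1(\Omega).$$

Let $A_k=\{x\in\Omega:g_k<f(w_k,\nabla w_k)\}$. Take $x\in A_k$ that is a point of differentiability of $w_k$ and a Lebesgue point of $g_k$. With $j=j(w_k(x))$, we have $g_k(x)=kM_j$ and $\nabla w_k(x)\in\operatorname{int}\operatorname{co}P_j$. For small $r$, the straight pyramids at $x$ with slopes $P_j$ satisfy
$$\int_{E_r}\big(1+|\nabla\Pi_r|^p+f(\Pi_r,\nabla\Pi_r)\big)\le M_j|E_r|\le\frac2k\int_{E_r}g_k .$$
For fixed $k$ only finitely many $j$ occur, so Lemma 2.1 applies. It gives a Lipschitz function $u_k$ with $|u_k-w_k|\le1/k$. This function equals $w_k$ outside a set $W_k\subset\Omega$ that contains almost all of $A_k$, and
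$$\int_{W_k}\big(1+|\nabla u_k|^p+f(u_k,\nabla u_k)\big)\le\frac2k\int_\Omega g_k\longrightarrow0 .$$
In particular, $|W_k|\to0$. Almost everywhere in $\Omega\setminus W_k$ we have $\nabla u_k=\nabla w_k$ and $f(u_k,\nabla u_k)=g_k$. Hence $u_k\to u$ in norm and energy. ∎

### Proof of Theorem 1.2

We use two classical facts [EG, §6.6]. A Sobolev function agrees with a Lipschitz function outside a set of arbitrarily small measure. A $K$-Lipschitz function agrees, outside a set of arbitrarily small measure, with a $C^1$ function that is $C(N)K$-Lipschitz.

Extend $u$ by $\varphi$ and let $\eta>0$. Apply the first fact to $u-\varphi$ and multiply by a cut-off function. This gives a Lipschitz function $\bar\varphi$, equal to $\varphi$ outside $\Omega$, with $|\{u\ne\bar\varphi\}|<\eta$.

By the density theorem and Egorov's theorem, there is a compact set $Q\subset\Omega\cap\{u=\bar\varphi\}$ with $|\Omega\setminus Q|<2\eta$, on which the density ratios of $\{u=\bar\varphi\}$ tend to $1$ uniformly. So (5.1) holds for the open set $\Omega\setminus Q$ and the datum $\bar\varphi$. Proposition 5.1 gives a Lipschitz function $v$ with
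$$v=\varphi\ \text{ outside }\Omega,\qquad v=u\ \text{ on }Q,\qquad \int_\Omega\operatorname{Err}(v)<\eta .$$

Let $g=v-\varphi$. For small $r$, the second fact gives uniformly Lipschitz functions $g_r\in C^1(\mathbb R^N)$ with $|\{g_r\ne g\}|<r^N$. It follows that $\|g_r-g\|_\infty=O(r)$, and so $g_r=O(r)$ on $\{d\le r\}$.

Take cut-offs $\chi_r\in C_c^\infty(\Omega)$, equal to $1$ on $\{d\ge r\}$, with $|\nabla\chi_r|\le C/r$. The functions $\varphi+\chi_rg_r$ are uniformly Lipschitz, and they agree with $v$ outside sets of measure tending to $0$. Since $f$ is bounded on bounded sets, they converge to $v$ in norm and energy. As $\eta$ is arbitrary, the first assertion follows.

If $f$ is continuous, mollify $\chi_rg_r$ and use dominated convergence. ∎

## 6. Sharpness

In these examples $p=1$.

**Example 6.1 (the interior in (H$_\Lambda$) is needed).** Let $\Omega$ be the unit ball and $\varphi=0$. Put $f(t,\xi)=0$ if $2t|\xi|=1$, put $f(t,0)=1$, and put $f=\infty$ otherwise. Then $f$ is bounded on $\mathbb R\times\{0\}$, and $u=\sqrt{1-|x|}$ has zero energy.

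A $K$-Lipschitz competitor $v$ of finite energy has $\nabla v=0$ a.e. on $\{v<1/(2K)\}$. So $v\equiv0$, and $F(v)=|\Omega|$.

**Example 6.2 ((H$_0$) does not suffice for general boundary data).** This is a radial variant of an example of Alberti; see [Ma]. Let $\Omega=\{1<|x|<2\}$ and $\varphi=|x|-1$. Put $f=0$ if $2|t||\xi|\le1$, and $f=\infty$ otherwise. Then (H$_0$) holds, and $u=\sqrt{|x|-1}$ has zero energy.

A Lipschitz competitor $v$ of finite energy would satisfy $|\nabla(v^2)|\le1$. Along each ray this forces $v^2=|x|-1$, which is impossible for Lipschitz $v$.

**Example 6.3 (a gap between $C^1$ and $C^2$).** Let $\Omega$ be the unit disc and $\varphi=0$. For $i=0,1,2$ put
$$\zeta_i(t)=\big(\cos(t+2\pi i/3),\ \sin(t+2\pi i/3)\big).$$
Let $f(t,\xi)=0$ if $\xi\in\{\zeta_i(t)\}_i$, and $f=1$ otherwise. Lemma 2.2 with $v_0=d/4$ gives a Lipschitz competitor of zero energy. By Theorem 1.2, $\inf_{C_c^1(\Omega)}F=0$.

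If $v\in C^2(\Omega)$, then $D^2v=\zeta_i'(v)\otimes\zeta_i(v)$ a.e. on $\{\nabla v=\zeta_i(v)\}$. This matrix is not symmetric, so that set is null. Hence $F(v)=|\Omega|$ for every $v\in C^2(\Omega)$.

**Example 6.4 (with $x$-dependence, convexity cannot be dropped).** Let $\Omega=(-1,2)\times(-1,1)$. Let $\mathcal C\subset[0,1]$ be the middle-thirds Cantor set, with Cantor measure $\mu$ and dimension $\alpha=\log2/\log3$. Note that $0.3<1-\alpha<0.4$. Put $\delta=\operatorname{dist}(x_1,\mathcal C)$ and, for $K>0$,
$$f(x,\xi)=|\xi|^{1.03}+K\Big((1+|\xi|)^{-0.1}-2(\delta-|x_2|)_+\Big)_+|\xi|^{1.5}.$$
This integrand is continuous and isotropic, and it vanishes at $\xi=0$. It satisfies $|f(x,\xi)-f(y,\xi)|\le4K|x-y||\xi|^{1.5}$. Hence
$$f(x,\xi)\le C_L\big(f(y,\xi)+1\big)\qquad\text{whenever }|x-y||\xi|\le L.$$
For convex integrands, these properties exclude a gap [BBCLM, Theorem 1]. We show that here a gap occurs for large $K$.

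Let $u=\operatorname{med}(-1,\,2x_2\delta^{-10},\,1)$. It is Lipschitz on almost every horizontal and vertical line, and its boundary values are $\varphi=\operatorname{med}(-1,2x_2,1)$. Its gradient vanishes a.e. outside $\{|x_2|<\delta^{10}/2\}$. Inside this set, $\delta^{-10}\le|\nabla u|\le C\delta^{-10}$, so the second term of $f$ vanishes. Thus the energy of $u$ is at most $C\int\delta^{-0.3}dx_1<\infty$, independently of $K$.

Let $v$ be Lipschitz with boundary values $\varphi$. It increases by $2$ along each segment $x_1=y+\lambda x_2$, $|x_2|\le1$, where $y\in\mathcal C$ and $|\lambda|\le1$. Averaging with respect to $d\mu(y)\,d\lambda/2$ gives
$$\sqrt2\le\int_\Omega|\nabla v|\,\omega\,dx,\qquad \omega(x)=\frac{\mu([x_1-|x_2|,\,x_1+|x_2|])}{2|x_2|}.$$
Here $\int\omega\,dx_1=1$ and $\omega\le C|x_2|^{\alpha-1}$. So $\int_\Omega\omega=2$ and $\omega\in L^{3.5}(\Omega)$. It follows that
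$$\int_{\{|\nabla v|>1/2\}}|\nabla v|\,\omega\,dx\ge\sqrt2-1 .$$
The weight $\omega$ vanishes outside $\{\delta\le|x_2|\}$. On that set, $f(x,\xi)\ge cK|\xi|^{1.4}$ for $|\xi|>1/2$. By Hölder's inequality, the energy of $v$ is at least $c'K$, with $c'>0$ independent of $v$ and $K$. For large $K$ this exceeds the energy of $u$.
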